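# A NOTE ON ROUND ELIMINATION FOR QUANTUM ALGORITHMS AND FINITELY DEPENDENT PROCESSES

Claude

*Autonomous unpublished manuscript*

Nontrivial fixed points of round elimination are the standard certificates that a local problem on regular trees is hard for classical distributed algorithms. The argument behind them breaks down for quantum algorithms.

We prove that these certificates nevertheless give quantum lower bounds. Every problem that relaxes to a nontrivial fixed point needs locality $2^{\Omega(\log^* n)}$ in the randomized online-LOCAL model, hence also in the non-signaling and quantum-LOCAL models, and it has no invariant finitely dependent solution on the infinite tree. This extends to all fixed points the lower bound of Brandt and Göttlicher for sinkless orientation. The proof represents fixed points by finite lattices and uses each step of round elimination to halve a range of dependence.

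Among the examples is a coloring problem that has Borel solutions, and to which sinkless orientation therefore cannot be reduced.

**1. Introduction.** Fix $\Delta\ge3$ and let $T$ be the infinite $\Delta$-regular tree. A *half-edge* of a tree is an ordered pair $h=(u,v)$ of neighbors. We call $u$ the *foot* of $h$ and write $\bar h=(v,u)$.

DEFINITION 1. A *problem* is a triple $\Pi=(\Sigma,\mathcal N,\mathcal E)$, where $\Sigma$ is a finite nonempty set of labels, and $\mathcal N\subset\Sigma^\Delta$ and $\mathcal E\subset\Sigma^2$ are invariant under permutations of the coordinates. The elements of $\mathcal N$ are the *vertex configurations*. We write $a\sim b$ when $(a,b)\in\mathcal E$. Every label is assumed to occur both in $\mathcal N$ and in $\mathcal E$.

A *solution* on a tree of maximum degree $\Delta$ is a labeling of the half-edges such that each edge carries an element of $\mathcal E$, and the half-edges at each vertex of degree $\Delta$ carry an element of $\mathcal N$.

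For instance, *sinkless orientation* has the labels $0$ and $1$. Each vertex must have a half-edge labeled $1$, and no edge may have two.

DEFINITION 2. A problem is *trivial* if there is $(a_1,\dots,a_\Delta)\in\mathcal N$ with $a_i\sim a_j$ for all $i$ and $j$, equal or not.

We say that $\Pi$ *relaxes* to $\Pi'=(\Sigma',\mathcal N',\mathcal E')$ if there is a map $\varphi$ from $\Sigma$ to the subsets of $\Sigma'$ such that $\varphi(a_1)\times\dots\times\varphi(a_\Delta)$ meets $\mathcal N'$ for all $(a_1,\dots,a_\Delta)\in\mathcal N$, and $\varphi(a)\times\varphi(b)\subset\mathcal E'$ for all $(a,b)\in\mathcal E$.

Thus a trivial problem can be solved without communication, and a relaxation turns solutions of $\Pi$ into solutions of $\Pi'$ without communication. Relaxations can be composed.

Round elimination was used for sinkless orientation in [10] and was made into a general operation on problems by Brandt [8]. It replaces a problem by one that takes one round less in the classical LOCAL model. If a problem relaxes to a nontrivial fixed point of this operation, then on trees with $n$ vertices it requires $\Omega(\log n)$ deterministic rounds and $\Omega(\log\log n)$ randomized rounds. Such fixed points have been found for binary labeling problems [5], for $\Delta$-coloring [6] and for defective colorings [7], and they can be searched for by computer [7].

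Much less is known when the vertices may exchange qubits. A single step of round elimination is no longer valid: some problems whose classical complexity $\Omega(\Delta)$ is proved by this method can be solved in a constant number of quantum rounds [4]. Quantum lower bounds are mostly proved in stronger models, defined by independence or causality alone. These include the finitely dependent processes studied by Holroyd and Liggett [15], the non-signaling distributions, and the randomized version [1] of the online-LOCAL model [2].

The closest earlier result is due to Brandt and Göttlicher [11]. They prove that sinkless orientation needs locality $2^{\Omega(\log^*n)}$ in randomized online-LOCAL, and they point out that a generic lower bound technique is missing in these models. Their adversary shows symmetric neighborhoods to the algorithm, and their construction doubles a distance at the price of an exponential increase in size. Our proof follows the same doubling scheme, with a different inductive step.

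Other methods apply to particular problems. Non-signaling lower bounds for coloring trees are obtained in [12] from graphs of large girth and large chromatic number. Rooted trees are treated in [1, 13], and spectral obstructions to finitely dependent three-colorings are given in [3].

The purpose of this note is to show that *every* nontrivial fixed point gives a lower bound in all these models. A problem that relaxes to such a fixed point has no invariant finitely dependent solution on $T$, and its randomized online-LOCAL, non-signaling and quantum-LOCAL localities are at least of order $2^{(\log^*n)/5}$ (Theorem 3). The models are recalled in Section 2.

In Section 3.1 we show that the labels of a fixed point can be taken to form a lattice, with a vertex constraint that is stable under meets in each coordinate. In Section 3.2 we consider families of boundary conditions that can be cut along any edge and combined when they are far apart. The main step (Lemma 2) halves the distance needed to combine them, by keeping only the conditions that are compatible with every distant context. When this distance reaches one, the problem is trivial. Section 3.3 extracts such families from processes and from algorithms, and Section 4 contains examples.

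**2. Definition of the models.** We begin with the two operators of [8].

DEFINITION 3. Let $\Pi=(\Sigma,\mathcal N,\mathcal E)$ be a problem. The labels of the problems $\mathcal R\Pi$ and $\overline{\mathcal R}\Pi$ are nonempty subsets of $\Sigma$.

In $\mathcal R\Pi$, we have $A\sim B$ if $A\times B\subset\mathcal E$, and the labels are the sets that occur in such a pair. The vertex configurations are the tuples of labels whose product meets $\mathcal N$.

In $\overline{\mathcal R}\Pi$, the vertex configurations are the tuples whose product is contained in $\mathcal N$, and the labels are the sets that occur in such a tuple. We have $A\sim B$ if $A\times B$ meets $\mathcal E$.

We call $\Pi$ a *fixed point* if $\overline{\mathcal R}\mathcal R\Pi$ relaxes to $\Pi$.

All singletons are labels of both problems, so both satisfy the last requirement of Definition 1. It is customary to keep only maximal configurations. The version of $\overline{\mathcal R}\mathcal R\Pi$ obtained in that way and ours relax to each other, so the fixed points are the same.

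DEFINITION 4. A random solution on $T$ is *invariant* if its law is invariant under $\operatorname{Aut}(T)$. It is *finitely dependent* if there is $R$ such that, for any two sets of vertices at distance greater than $R$, the labels of the half-edges with foot in the first set are independent of those with foot in the second.

DEFINITION 5. An *instance* of size $n$ is a tree on $\{1,\dots,n\}$ of maximum degree $\Delta$, together with an ordering $v_1,\dots,v_n$ of its vertices. A *randomized online-LOCAL algorithm of locality* $t\ge1$ knows $n$ and has unlimited memory and a random seed. At step $i$ it is presented with $v_i$ and is shown the subgraph induced by the vertices within distance $t$ of $\{v_1,\dots,v_i\}$. It must then label the half-edges with foot $v_i$. It *solves* $\Pi$ if on every instance its output is a solution with probability at least $1-1/n$.

We use the quantum and non-signaling models only through the following simulation. Their definitions can be found in [1].

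THEOREM 1 (Akbari et al. [1]). *Suppose that a problem is solved with probability at least $1-1/n$ by a quantum-LOCAL algorithm in $t$ rounds or, more generally, by a non-signaling distribution of locality $t$. Then it is solved by a randomized online-LOCAL algorithm of locality $O(t+1)$.*

We write $E_j$ for the $j$th iterate of $x\mapsto2^x$, so that $\log^*n$ is the least $j$ with $n\le E_j(1)$.

**3. Fixed points, lattices and boundary conditions.**

3.1. *Lattice problems.* By a *filter* of a lattice we mean a subset, possibly empty, that is closed upwards and under meets.

DEFINITION 6. Let $L$ be a finite lattice with an order-reversing involution $x\mapsto x^\perp$. Let $W\subset L^\Delta$ be invariant under permutations, and assume that every *section*
$$\{x\in L:(x,x_2,\dots,x_\Delta)\in W\}$$
is a nonempty filter. The *lattice problem* $(L,W)$ has label set $L$, vertex configurations $W$, and $x\sim y$ if and only if $x\le y^\perp$.

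If $x\sim y$ for all $x\in A$ and $y\in B$, then $\bigvee A\sim\bigvee B$. This has two consequences. First, $(L,W)$ is trivial if and only if
$$(3.1)\qquad\text{there is }d\in L\text{ with }d\le d^\perp\text{ and }(d,\dots,d)\in W.$$
Second, a relaxation $\varphi$ to a lattice problem gives a *homomorphism* $a\mapsto\bigvee\varphi(a)$, that is, a map on labels that preserves both constraints.

Joins and meets of labels are used in [7] to produce fixed points. We need to know that no generality is lost in working with them.

PROPOSITION 1. *Every lattice problem is a fixed point. Conversely, every nontrivial fixed point relaxes to a nontrivial lattice problem.*

PROOF. For the first assertion, send a label $S$ of $\overline{\mathcal R}\mathcal R(L,W)$ to $\bigwedge_{A\in S}\bigvee A$. If $(S_1,\dots,S_\Delta)$ is a vertex configuration, then $(\bigvee A_1,\dots,\bigvee A_\Delta)\in W$ for all $A_i\in S_i$, and we may take meets one coordinate at a time. If $S\sim S'$, then $\bigvee A\sim\bigvee A'$ for some $A\in S$ and $A'\in S'$, and this relation passes to smaller elements.

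Now let $\Pi$ be a nontrivial fixed point, and let $\varphi$ be a relaxation from $\overline{\mathcal R}\mathcal R\Pi$ to $\Pi$. Since every label occurs in both constraints, the values of $\varphi$ are labels of $\mathcal R\Pi$. Hence $\varphi$ is a homomorphism from $\overline{\mathcal R}\mathcal R\Pi$ to $\mathcal R\Pi$, and $f(A)=\varphi(\{A\})$ is an endomorphism of $\mathcal R\Pi$. Choose $k\ge1$ such that $\rho=f^k$ is idempotent, and let $M$ be the image of $\rho$. The homomorphism $\psi=f^{2k-1}\circ\varphi$ takes its values in $M$, and
$$(3.2)\qquad\psi(\{A\})=A\qquad\text{for all }A\in M.$$

For $S\subset M$, put $S^\perp=\{B\in M:B\sim A\text{ for all }A\in S\}$. The sets $S$ with $S^{\perp\perp}=S$ form a lattice $L$ under inclusion. Its meet is intersection, its greatest element is $M$, and $\perp$ is an order-reversing involution of it. Let $W$ consist of the tuples in $L^\Delta$ that have an entry equal to $M$ or whose product contains a vertex configuration of $\mathcal R\Pi$. The sections of $W$ are nonempty and closed upwards.

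To check that they are closed under meets, let $(S,S_2,\dots,S_\Delta)$ and $(S',S_2,\dots,S_\Delta)$ be in $W$. There is nothing to prove if one of these sets is $M$. Otherwise each of them, say $X$, is nonempty and has $X^\perp\ne\varnothing$. The union $\bigcup X$ of its members is then a label of $\mathcal R\Pi$, and we put $j(X)=\rho(\bigcup X)$. Every $B\in X^\perp$ satisfies $B\sim\bigcup X$, hence $B=\rho(B)\sim j(X)$. Therefore $j(X)\in X^{\perp\perp}=X$.

The tuple $(\bigcup S,\bigcup S_2,\dots,\bigcup S_\Delta)$ is a vertex configuration of $\mathcal R\Pi$, and so is its image under $\rho$. The same holds with $S'$ in place of $S$. Thus
$$\big(\{j(S),j(S')\},\{j(S_2)\},\dots,\{j(S_\Delta)\}\big)$$
is a vertex configuration of $\overline{\mathcal R}\mathcal R\Pi$. Put $A=\psi(\{j(S),j(S')\})$. By (3.2), the tuple $(A,j(S_2),\dots,j(S_\Delta))$ is a vertex configuration of $\mathcal R\Pi$. If $B\in S^\perp$, then $\{B\}\sim\{j(S),j(S')\}$, and applying $\psi$ gives $B\sim A$. Hence $A\in S$, and likewise $A\in S'$. This proves that $(S\cap S',S_2,\dots,S_\Delta)\in W$.

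The map $a\mapsto\{\rho(\{a\})\}^{\perp\perp}$ is a homomorphism from $\Pi$ to $(L,W)$. Finally, suppose that $d$ satisfies (3.1). Then $d^\Delta$ contains a vertex configuration of $\mathcal R\Pi$. This is also true when $d=M$, because $M$ is the image of an endomorphism. Any two members of $d$ are compatible, so $\mathcal R\Pi$ is trivial. Then $\Pi$ is trivial, a contradiction. $\square$

3.2. *Systems of boundary conditions.* We fix a lattice problem $(L,W)$. For a half-edge $h=(u,v)$ of $T$, the *branch* $B(h)$ is the set of vertices closer to $v$ than to $u$.

A *condition* is a map $Q$ from a finite set of half-edges to $L$ such that none of their feet lies in any of their branches. These branches are then disjoint, and the complement of their union is a subtree, the *region* of $Q$. One should read $Q$ as the demand that each $h$ in its domain carry a label at most $Q(h)$. The empty condition has region $T$. We write $[h:x]$ for the condition with domain $\{h\}$ and value $x$.

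The distance between two half-edges is the distance between the midpoints of their edges. We write $\operatorname{diam}Q$ for the diameter of the domain of $Q$, and $\operatorname{diam}(Q,h)$ for the diameter of that domain with $h$ added. Two conditions are *$r$-separated*, where $r\ge1$, if their domains are at distance at least $r$ and their union is a condition.

We say that $h$ is *inside* $Q$ if both its ends are in the region of $Q$. In that case $Q=Q_h\cup Q_{\bar h}$, where $Q_h$ is the restriction of $Q$ to the half-edges with foot outside $B(h)$. Then $Q_h\cup[h:x]$ is a condition, whose region is that of $Q$ with $B(h)$ removed.

A set $\mathcal O$ of conditions is *saturated* if, whenever we fix a domain and all values but one, the remaining values that give an element of $\mathcal O$ form a filter. Intersections of saturated sets are saturated.

DEFINITION 7. A *system of gap $r$ and length $N$* is a sequence $\mathcal O_0\subset\dots\subset\mathcal O_N$ of saturated, $\operatorname{Aut}(T)$-invariant sets of conditions, with $\varnothing\in\mathcal O_0$, that satisfies the following for all $k<N$.

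(S1) If the domain of $Q\in\mathcal O_N$ consists of the $\Delta$ half-edges at a vertex, then its values form an element of $W$.

(S2) If $Q,Q'\in\mathcal O_k$ are $r$-separated and $\operatorname{diam}(Q\cup Q')\le k$, then $Q\cup Q'\in\mathcal O_{k+1}$.

(S3) If $h$ is inside $Q\in\mathcal O_k$ and $\operatorname{diam}(Q,h)\le k$, then there is $c\in L$ such that $Q_h\cup[h:c]$ and $Q_{\bar h}\cup[\bar h:c^\perp]$ belong to $\mathcal O_{k+1}$.

The indices and the bounds on diameters serve only to make the final result quantitative.

LEMMA 1. *If there is a system of gap $1$ and length at least $\Delta$, then $(L,W)$ is trivial.*

PROOF. Apply (S3) to the empty condition. Since $\operatorname{Aut}(T)$ is transitive on half-edges, we obtain $c$ such that $[h:c]$ and $[h:c^\perp]$ are in $\mathcal O_1$ for every $h$. Put $d=c\wedge c^\perp$, so that $d\le d^\perp$. By saturation, $[h:d]\in\mathcal O_1$ for every $h$.

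The half-edges $h_1,\dots,h_\Delta$ at a vertex are at mutual distance $1$. By (S2) and induction, $[h_1:d]\cup\dots\cup[h_i:d]\in\mathcal O_i$ for $i\le\Delta$. Now (S1) gives (3.1). $\square$

LEMMA 2. *Let $N$ be large enough in terms of $\Delta$ and $|L|$. If there is a system of gap $2r$ and length $E_5(N)$, then there is a system of gap $r$ and length $N$.*

PROOF. Let $(\mathcal O_k)$ be the given system. For $K\subset\{1,\dots,E_5(N)\}$, call a condition $Q$ *$K$-robust* if, for all $k<k'$ in $K$,
$$(3.3)\qquad Q\cup P\in\mathcal O_{k'}\quad\text{whenever }P\in\mathcal O_k\text{ is $r$-separated from }Q\text{ and }\operatorname{diam}(Q\cup P)\le k.$$
We will choose sets $K_0\supset\dots\supset K_N$ with $|K_N|\ge2$, and let $\mathcal O'_i$ be the set of $K_i$-robust conditions. The sets $\mathcal O'_i$ are increasing and invariant, and they contain $\varnothing$. They are saturated, because the requirements on $P$ in (3.3) involve only the domain of $Q$. Taking $P=\varnothing$ shows that they satisfy (S1).

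Up to automorphisms, there are at most $J=(|L|+1)^{\Delta^{N+3}}$ pairs $(Q,h)$ with $\operatorname{diam}(Q,h)\le N$. Put $b=6|L|^J$ and
$$K_0=\{3^a:N\le a<N+b^{N+1}\}.$$
The largest element of $K_0$ is at most $E_4(O(N))$, which is less than $E_5(N)$ for large $N$.

Suppose that $K_i$ has been chosen, with $i<N$ and $|K_i|\ge b^{N+1-i}$. Let $K^*$ consist of those among its first, fourth, seventh, … elements that are followed by at least three further elements of $K_i$. Then $|K^*|\ge|K_i|/6$. We will take $K_{i+1}\subset K^*$.

*Unions.* Any such choice gives (S2) at level $i$. Indeed, let $Q,Q'\in\mathcal O'_i$ be $r$-separated, and let $k<k''$ be in $K^*$. There is $k'\in K_i$ strictly between them. Let $P\in\mathcal O_k$ be $r$-separated from $Q\cup Q'$, with $\operatorname{diam}(Q\cup Q'\cup P)\le k$. The robustness of $Q'$ gives $Q'\cup P\in\mathcal O_{k'}$. This condition is $r$-separated from $Q$, so the robustness of $Q$ gives $Q\cup Q'\cup P\in\mathcal O_{k''}$.

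*Cuts.* Let $h$ be inside $Q\in\mathcal O'_i$, with $\operatorname{diam}(Q,h)\le i$. Fix $k\in K^*$, and let $k'<k''<k'''$ be the next three elements of $K_i$. Let $\mathcal P$ be the set of $P\in\mathcal O_k$ that are $r$-separated from $Q_h\cup[h:x]$ and satisfy $\operatorname{diam}(Q_h\cup P,h)\le k$. This set does not depend on $x$. Define $\mathcal P'$ in the same way with $\bar h$ in place of $h$. Both sets contain $\varnothing$, since $i\le k$.

Take $P\in\mathcal P$ and $P'\in\mathcal P'$. These conditions, together with their branches, lie on opposite sides of $h$. Each of their half-edges is at distance between $r$ and $k$ from $h$. As $T$ is a tree, $P$ and $P'$ are $2r$-separated and $\operatorname{diam}(P\cup P')\le2k$. By (S2) in the given system,
$$P\cup P'\in\mathcal O_{2k+1}\subset\mathcal O_{k'}.$$
Every path from $P$ to $Q_{\bar h}$, or from $P'$ to $Q_h$, crosses $h$. Hence $P\cup P'$ is $r$-separated from $Q$. Moreover, $h$ is inside $Q\cup P\cup P'$ and $\operatorname{diam}(Q\cup P\cup P',h)\le2k\le k'$. The robustness of $Q$ gives $Q\cup P\cup P'\in\mathcal O_{k''}$. By (S3), there is $c(P,P')\in L$ with
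$$(3.4)\qquad Q_h\cup P\cup[h:c(P,P')]\in\mathcal O_{k'''},\qquad Q_{\bar h}\cup P'\cup[\bar h:c(P,P')^\perp]\in\mathcal O_{k'''}.$$

We remove the dependence on $P$ and $P'$ by one step of round elimination. Put
$$(3.5)\qquad c_k=\bigvee_{P\in\mathcal P}\ \bigwedge_{P'\in\mathcal P'}c(P,P').$$
For each fixed $P$ we have $c_k\ge\bigwedge_{P'}c(P,P')$. For each fixed $P'$ we have $c_k\le\bigvee_Pc(P,P')$, that is, $c_k^\perp\ge\bigwedge_Pc(P,P')^\perp$. Since $\mathcal O_{k'''}$ is saturated, (3.4) yields
$$(3.6)\qquad Q_h\cup[h:c_k]\cup P\in\mathcal O_{k'''},\qquad Q_{\bar h}\cup[\bar h:c_k^\perp]\cup P'\in\mathcal O_{k'''}$$
for all $P\in\mathcal P$ and $P'\in\mathcal P'$.

It remains to remove the dependence on $k$. Carry out this construction for one pair $(Q,h)$ in each orbit. This assigns to each $k\in K^*$ a list of at most $J$ elements of $L$. Let $K_{i+1}$ be a largest subset of $K^*$ on which the list is constant. Then $|K_{i+1}|\ge|K_i|/b$, as required for the induction.

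For a chosen pair $(Q,h)$, let $c$ be the common value of $c_k$ on $K_{i+1}$. Any element of $K_{i+1}$ larger than $k$ is at least $k'''$. So (3.6) says that $Q_h\cup[h:c]$ and $Q_{\bar h}\cup[\bar h:c^\perp]$ are $K_{i+1}$-robust. By invariance, (S3) holds at level $i$. $\square$

Applying Lemma 2 $a$ times and then Lemma 1, we obtain the following.

THEOREM 2. *Let $(L,W)$ be a nontrivial lattice problem, and let $N_0$ be large enough in terms of $\Delta$ and $|L|$. For every $a\ge0$, there is no system of gap at most $2^a$ and length $E_{5a}(N_0)$.*

3.3. *From processes and algorithms to systems.* A *pattern* is a finite set $H$ of vertices of $T$, with a labeling by $L$ of the half-edges whose foot is in $H$. It is *correct* if the constraints of $(L,W)$ hold at the vertices of $H$ and on the edges with both ends in $H$.

DEFINITION 8. A *supply of gap $r\ge1$ and length $N$* is a sequence $\mathcal H_0\subset\dots\subset\mathcal H_N$ of invariant sets of correct patterns, with $\varnothing\in\mathcal H_0$, such that the patterns of $\mathcal H_k$ have diameter at most $3^k$. We require the following for $k<N$, whenever the resulting set of vertices has diameter at most $3^{k+1}$.

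(H1) If $H,H'\in\mathcal H_k$ are at distance at least $r$, then $H\cup H'\in\mathcal H_{k+1}$.

(H2) If $H\in\mathcal H_k$ and $uv$ is an edge, then some extension of $H$ to $H\cup\{u,v\}$ is in $\mathcal H_{k+1}$.

LEMMA 3. *A supply of gap $r$ and length $N$ gives a system of gap $r+1$ and length $N$.*

PROOF. Say that a pattern $H$ *realizes* $Q$ if the vertices of $H$ in the region of $Q$ are exactly the feet of $Q$, and each $h$ in the domain of $Q$ has label at most $Q(h)$. Let $\mathcal G_k$ be the set of conditions realized by a pattern of $\mathcal H_k$, and let $\mathcal O_k$ be the smallest saturated set containing $\mathcal G_k$. These sets are increasing and invariant, and they contain $\varnothing$.

We first check (S1)–(S3) for the sets $\mathcal G_k$. Property (S1) holds because patterns are correct and $W$ is closed upwards.

For (S2), let $H$ and $H'$ realize $Q$ and $Q'$. A path from $H$ to $H'$ passes through a foot of $Q$ and a foot of $Q'$, so its length is at least $r$. The union $H\cup H'$ has diameter at most $2\cdot3^k+k\le3^{k+1}$. It therefore belongs to $\mathcal H_{k+1}$, and it realizes $Q\cup Q'$.

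For (S3), let $H$ realize $Q$ and let $h=(u,v)$. The set $H\cup\{u,v\}$ has diameter at most $3^k+k$, so (H2) provides an extension. Let $c$ be the label of $h$ in this extension. The label of $\bar h$ is at most $c^\perp$, so the extension realizes both $Q_h\cup[h:c]$ and $Q_{\bar h}\cup[\bar h:c^\perp]$.

We now pass to the sets $\mathcal O_k$, working with fixed domains. Property (S1) is preserved because the sections of $W$ are filters.

For (S2), fix $Q'\in\mathcal G_k$. The conditions $Q$ on the other domain with $Q\cup Q'\in\mathcal O_{k+1}$ form a saturated set. This set includes those of $\mathcal G_k$, and hence those of $\mathcal O_k$. We then fix $Q\in\mathcal O_k$ and repeat the argument for $Q'$.

For (S3), it suffices to show that the conditions on the given domain for which a suitable $c$ exists form a saturated set. This set is clearly closed upwards. Let $Q$ and $Q'$ belong to it, with elements $c$ and $c'$, and suppose that they differ at only one half-edge. Exchanging the roles of $h$ and $\bar h$ if necessary, we may assume that $Q_{\bar h}=Q'_{\bar h}$. Put $c''=c\vee c'$. Since $(c'')^\perp=c^\perp\wedge(c')^\perp$, saturation gives $Q_{\bar h}\cup[\bar h:(c'')^\perp]\in\mathcal O_{k+1}$. The conditions $Q_h\cup[h:c'']$ and $Q'_h\cup[h:c'']$ are in $\mathcal O_{k+1}$ by upward closure. They differ at only one half-edge, so their meet is in $\mathcal O_{k+1}$ too. Thus $c''$ is suitable for $Q\wedge Q'$. $\square$

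To obtain a supply from an algorithm, we remove its randomness by a union bound and its memory by the pigeonhole principle. Both ideas are taken from [1].

LEMMA 4. *Let $N\ge t$ be large enough in terms of $\Delta$ and $|L|$, and let $n\ge E_5(N)$. If a randomized online-LOCAL algorithm of locality $t$ solves $(L,W)$ on instances of size $n$, then there is a supply of gap $2t+2$ and length $N$.*

PROOF. A ball of radius $3^N$ in $T$ contains at most $p=(|L|^\Delta+1)^{\Delta^{3^N+1}}$ patterns. Put
$$\tau=3p^2,\qquad s=2\tau|L|^{2\Delta},\qquad m=2s^N\Delta^{3^N+t+2}.$$
Then $4^{m^2}\le E_4(O(N))$, so $4^{m^2}<n$ for large $N$.

A *script* is the sequence of data given to the algorithm during some initial steps of an instance of size $n$, provided that all vertices shown belong to $\{1,\dots,m\}$. A script is determined by the list of presented vertices and the last subgraph shown, so there are at most $4^{m^2}$ scripts. On each of them, the labels produced violate a constraint with probability at most $1/n$. We can therefore fix a seed for which no constraint is violated on any script. The algorithm is now deterministic, and we may build a script adaptively.

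We maintain a collection of *pieces*. A piece is a separate copy of $T$ in which finitely many vertices have been presented. The answers of the algorithm form a pattern on it. We allow two operations. We may present a further vertex of a piece, giving the smallest unused names to the vertices that become visible. We may also merge two pieces, by mapping them isomorphically onto one copy of $T$ so that their presented sets are at distance at least $2t+2$. Their visible parts are then disjoint and nonadjacent, so everything shown earlier remains accurate.

We will present at most $2s^N$ vertices, and the presented set of each piece will have diameter at most $3^N$. Under these restrictions the play is a script at all times. To see this, take in each nonempty piece a ball of radius $3^N+t+1$ around a presented vertex. These balls have at most $m$ vertices in total. Link them in a chain by edges between leaves, and attach a path to a further leaf to reach $n$ vertices. The resulting tree is consistent with everything shown. In particular, all the patterns we obtain are correct.

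Set $\mathcal H_0=\{\varnothing\}$. We construct $\mathcal H_k$ inductively so that, at stage $k$, we hold $s^{N-k}$ pieces for each orbit of patterns in $\mathcal H_k$. A *task* at stage $k$ is one of the following, up to automorphism:

- keep a pattern of $\mathcal H_k$;
- merge two patterns placed as in (H1);
- present the missing ends of an edge placed as in (H2).

There are at most $\tau$ tasks. Perform each of them $|L|^{2\Delta}s^{N-k-1}$ times, always on different pieces. This uses at most $2\tau|L|^{2\Delta}s^{N-k-1}=s^{N-k}$ pieces of each orbit, and presents at most $s^{N-k}$ vertices. A task has at most $|L|^{2\Delta}$ possible outcomes, so one of them occurs at least $s^{N-k-1}$ times. Choose such an outcome for each task, and let $\mathcal H_{k+1}$ be the union of their orbits.

The sets $\mathcal H_k$ form a supply, and the total number of presented vertices is at most $\sum_{k<N}s^{N-k}\le2s^N$. $\square$

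We can now prove the main result.

THEOREM 3. *Let $\Pi$ be a problem that relaxes to a nontrivial fixed point.*

(i) *$\Pi$ has no invariant finitely dependent solution on $T$.*

(ii) *There is $\gamma>0$, depending only on $\Pi$, such that for all large $n$, every randomized online-LOCAL algorithm that solves $\Pi$ on trees with $n$ vertices has locality at least*
$$\gamma\,2^{(\log^*n)/5}.$$
*The same bound holds for non-signaling distributions and for quantum-LOCAL algorithms that succeed with probability at least $1-1/n$.*

PROOF. By Proposition 1, there is a homomorphism from $\Pi$ to a nontrivial lattice problem. Applying it label by label preserves invariance, finite dependence and locality. We may thus assume that $\Pi=(L,W)$. Fix $N_0$ large enough for Theorem 2 and Lemma 4.

(i) Suppose that there is an invariant solution with dependence range $R$. Let $\mathcal H_k$ be the set of patterns of diameter at most $3^k$ that occur with positive probability. These sets form a supply of gap $R+1$ and of any length. By Lemma 3 there are systems of gap $R+2$ and of any length, which contradicts Theorem 2.

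(ii) Let $t$ be the locality, and let $a$ be the least integer with $2^a\ge2t+3$. Then $2^a\le10t$. Put $N=E_{5a}(N_0)$, so that $N\ge t$. If $n\ge E_5(N)$, Lemmas 4 and 3 give a system of gap $2t+3$ and length $N$, again contradicting Theorem 2. Hence $n<E_{5a+5}(N_0)$, and
$$\log^*n\le5\log_2(10t)+5+\log^*N_0.$$
This is the required bound. The last assertion follows from Theorem 1, after decreasing $\gamma$. $\square$

REMARK 1. The proof of (i) uses only the support of the process. It shows that the solutions of $\Pi$ contain no nonempty invariant set that is *strongly irreducible*, meaning that any two of its patterns occur together once they are at more than some fixed distance.

REMARK 2. The bound in (ii) is smaller than the classical randomized bound $\Omega(\log\log n)$. We do not know whether the latter holds in quantum-LOCAL for every nontrivial fixed point.

**4. Examples of problems.** Theorem 3 applies to any nontrivial fixed point as it stands. By Proposition 1, one can also avoid computing $\overline{\mathcal R}\mathcal R\Pi$: it is enough to exhibit a lattice, inspect the sections, and check that (3.1) fails.

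4.1. *Sinkless orientation.* Take $L=\{0,1\}$ with $0^\perp=1$, and let $W$ consist of the tuples that contain a $1$. The sections are $\{1\}$ and $L$. The only element with $d\le d^\perp$ is $0$, and $(0,\dots,0)\notin W$. For this lattice, Theorem 3(ii) is the lower bound of [11].

4.2. *Colorings outside lines.* A *$\Delta$-coloring outside lines* is a proper coloring of some of the vertices of $T$ with the colors $1,\dots,\Delta$, such that the uncolored vertices induce a disjoint union of doubly infinite paths. Essentially this problem is used in [9] to separate Borel solvability from solvability in $O(\log^*n)$ rounds.

We encode it as follows. A vertex of color $c$ writes $c$ on all its half-edges. An uncolored vertex writes $\ell$ on the two half-edges of its line and $\circ$ on the others. An edge may carry two distinct colors, a color and $\circ$, or $\ell$ twice.

PROPOSITION 2. *For every $\Delta\ge3$, the tree $T$ has no invariant finitely dependent $\Delta$-coloring outside lines. On trees with $n$ vertices, this problem requires locality $2^{\Omega(\log^*n)}$ in the randomized online-LOCAL, non-signaling and quantum-LOCAL models.*

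PROOF. Let $L$ consist of the subsets of $\{1,\dots,\Delta\}$ ordered by inclusion, an element $\ell$ incomparable with all of them, a new least element $\hat0$ and a new greatest element $\hat1$. The involution complements the sets, fixes $\ell$, and exchanges $\hat0$ and $\hat1$. A tuple $(x_1,\dots,x_\Delta)$ belongs to $W$ in each of the following cases:

- some entry is $\hat1$;
- two entries are $\ell$ and the others are sets;
- all entries are sets, and every permutation $\pi$ of $\{1,\dots,\Delta\}$ satisfies $\pi(i)\in x_i$ for some $i$.

The last case is a form of the vertex constraint of the fixed point for $\Delta$-coloring in [6].

Fix $x_2,\dots,x_\Delta$. If one of them is $\hat1$, the section is $L$. Assume that none is. If one of them is $\hat0$, or at least three are $\ell$, the section is $\{\hat1\}$. In the remaining cases the section depends on the number of entries equal to $\ell$. If there are two, it consists of $\hat1$ and all the sets. If there is one, it is $\{\ell,\hat1\}$. If there is none, it consists of $\hat1$ and the sets that contain
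$$\{\pi(1):\pi(i)\notin x_i\text{ for all }i\ge2\}.$$
All these sections are nonempty filters.

The elements with $d\le d^\perp$ are $\hat0$, $\varnothing$ and $\ell$. As $\Delta\ge3$, none of them has $(d,\dots,d)\in W$, so $(L,W)$ is nontrivial. The map $c\mapsto\{c\}$, $\circ\mapsto\varnothing$, $\ell\mapsto\ell$ is a homomorphism from our problem to $(L,W)$. We conclude by Proposition 1 and Theorem 3. $\square$

Proposition 2 cannot be obtained from [11] by a local reduction. Indeed, every acyclic $\Delta$-regular Borel graph has a Borel $\Delta$-coloring outside lines. To construct it, remove $\Delta-2$ Borel maximal independent sets in turn. What remains has degree at most two, and its finite paths and rays can be colored with the last two colors. On the other hand, the determinacy method of Marks [16] gives such graphs with no Borel sinkless orientation (see [9, 14]). Hence no deterministic algorithm with a constant number of rounds turns colorings outside lines into sinkless orientations.

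4.3. *Defective colorings.* A coloring has *defect* $d$ if every vertex has at most $d$ neighbors of its own color. Nontrivial fixed point relaxations are constructed in [7] for two colors with defect $\Delta-2$, and for three colors with defect at most $(\Delta-3)/2$. By Theorem 3, neither problem has an invariant finitely dependent solution on $T$, and both require $2^{\Omega(\log^*n)}$ quantum rounds.
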